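\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*)}

\newtheoremstyle{res}{}{}{\itshape}{}{\bfseries}{.}{5pt}{(\thmnumber{#2}) \thmname{#1}}
\theoremstyle{res}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheoremstyle{rmk}{}{}{\normalfont}{}{\bfseries}{.}{5pt}{(\thmnumber{#2}) \thmname{#1}}
\theoremstyle{rmk}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheoremstyle{pnt}{}{}{\normalfont}{}{\bfseries}{}{5pt}{(\thmnumber{#2})}
\theoremstyle{pnt}
\newtheorem{pa}[thm]{}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
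\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Br}{Br}

\title[General type and weak approximation]{Varieties of general type and weak approximation over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rational points of a smooth projective variety of general type over a function field are nowhere dense among its local points, at every place and in every characteristic.
Over a global function field their closure has Hausdorff dimension smaller than the dimension of the variety.
In particular, no variety of general type over such a field satisfies weak approximation, even away from finitely many places.
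This is the local consequence of the Bombieri--Lang conjecture, and it holds although in positive characteristic the rational points can be Zariski dense.
The same results hold for integral points on varieties of log general type.
We deduce that over a global function field weak approximation fails, with no Brauer--Manin obstruction, on every smooth complete intersection of general type and dimension at least three that has an adelic point.
\end{abstract}

\maketitle

\section{Introduction}

The Bombieri--Lang conjecture \cite{Lan86} predicts that the rational points of a positive-dimensional variety of general type $X$ over a number field $K$ are not Zariski dense.
If this is so, then for every place $v$ of $K$ the set $X(K)$ is nowhere dense in the manifold $X(K_v)$.
In particular, a variety of general type should never satisfy \emph{weak approximation}, except for lack of local points.
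Even this weak consequence of the conjecture is open.
Minchev \cite{Min89} showed that weak approximation fails when $X$ is not geometrically simply connected, but on a smooth hypersurface of dimension at least three there are neither \'etale covers nor Brauer classes to work with.
The examples of Sarnak and Wang \cite{SW95} and of Poonen \cite{Poo01}, which violate local-global principles on hypersurfaces and complete intersections, depend on Lang's conjectures.

The same problem can be posed when $K$ is the function field of a curve over a field $k$.
If $k=\mathbb C$, weak approximation forces $X$ to be rationally connected, see \cite{Has10}.
This is a geometric statement about families of curves, and it gives no information when $k$ is finite.
Over a global function field the direct analogue of the Bombieri--Lang conjecture is moreover false.
For example, Shioda \cite{Shi74} proved that the Fermat surface of degree $p+1$ is geometrically unirational in characteristic $p\geq5$, and further examples are discussed in \cite{AV96}.
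Rational points over function fields are understood for special classes of varieties.
These include curves \cite{Man63,Gra65,Sam66}, subvarieties of abelian varieties \cite{Hru96}, varieties with ample cotangent bundle \cite{Nog81,GR18}, and, in characteristic zero, sufficiently general hypersurfaces of large degree \cite{Mou12}.
Kebekus, Pereira and Smeets \cite{KPS22} used a fibration over an orbifold curve to construct a simply connected fourfold over a global function field on which the Brauer--Manin obstruction is insufficient.
To our knowledge, the question for an arbitrary variety of general type over a global function field has remained open.

In this paper we answer it.
We prove that \emph{if $X$ is a smooth projective variety of general type and of dimension $n\geq1$ over a function field $K$, then $X(K)$ is nowhere dense in $X(K_v)$ for every place $v$} (Theorem~\ref{main}).
There is no hypothesis on the characteristic, on the cotangent bundle or the fundamental group of $X$, or on its variation in moduli.
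When $K$ is a global field, the closure of $X(K)$ has Hausdorff dimension at most $n-\eta$, for some $\eta>0$ independent of $v$.
For the reductions modulo $p$ of a fixed variety over $\Q(t)$ we improve this bound to $n-1+O(1/p)$, whose main term is optimal (Theorem~\ref{largep}).
Theorem~\ref{main} also applies to integral points on pairs of log general type and, when $k$ is perfect, to varieties that are regular but not smooth.

The reason behind these results is that the rational points of $X$, which need not satisfy any algebraic equation, always satisfy an algebraic \emph{differential} equation (Theorem~\ref{equation}).
The idea of differentiating rational points goes back to Manin and Grauert, and Hasse derivatives were used for this purpose in positive characteristic by Buium and Voloch \cite{BV96}.
Our equations come from jet differentials.
Their existence on complex varieties of general type is due to Green and Griffiths \cite{GG80} for surfaces and to Demailly \cite{Dem11} in general; see \cite{CDR20} for the logarithmic case.
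Cadorel \cite{Cad} found an algebraic proof, which yields Hasse--Schmidt jet differentials over any algebraically closed field.
We need a version of this theorem in which the jets are taken over $k$ while the variety is only projective over $K$, and we include a short proof of it.
It follows Demailly's probabilistic idea and, like Cadorel's proof, splits the cotangent bundle on a modification.
It uses Fujita's vanishing theorem in place of Morse inequalities.

The paper is organized as follows.
In Section~\ref{s:jets} we recall Hasse derivatives and jet differentials.
In Section~\ref{s:sections} we construct global jet differentials, and in Section~\ref{s:equations} we use them to produce a differential equation for the rational points.
In Section~\ref{s:closures} we study the local solutions of such equations and prove the main theorems.
Section~\ref{s:applications} contains applications to weak approximation, to the Brauer--Manin obstruction and to moduli of curves.

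\section{Hasse derivatives and jet differentials}\label{s:jets}

In this section we fix our notation and describe the bundles of jet differentials.
We refer to \cite{Voj07} for jet schemes in arbitrary characteristic.

\begin{pa}
Let $k$ be a field and let $K$ be a finite separable extension of the rational function field $k(t)$.
We denote by $C$ the regular projective $k$-curve with function field $K$.
A \emph{place} of $K$ is a closed point $v$ of $C$, which we identify with the corresponding discrete valuation.
We write $\OO_v\subset K$ for its local ring, $\pi_v$ for a uniformizer, and $K_v$ for the completion of $K$.
The \emph{degree} of an element $f$ of $K$ is the degree of its divisor of poles.
It equals $[K:k(f)]$ when $f$ is transcendental over $k$.
\end{pa}

\begin{pa}\label{hasse}
There is a unique homomorphism of $k$-algebras
\[
\tau\colon K\longrightarrow K[[\eps]],\qquad \tau(f)=\sum_{i\geq0}D_i(f)\eps^i,
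\]
such that $D_0$ is the identity and $\tau(t)=t+\eps$.
The maps $D_i$ are the \emph{Hasse derivatives} with respect to $t$.
They satisfy $i!\,D_i=D_1^i$, and they preserve $\OO_v$ whenever $t$ is an \'etale coordinate of $C$ at $v$.

Given $c=(c_1,\ldots,c_r)\in K^r$, we substitute $c_1\eps+\cdots+c_r\eps^r$ for $\eps$ and obtain a homomorphism
\[
\delta^c\colon K\longrightarrow K[\eps]/(\eps^{r+1}),\qquad \delta^c(f)=\sum_{i=0}^r\delta^c_i(f)\eps^i.
\]
We have $\delta^c_i(t)=c_i$ for $i\geq1$.
Each $\delta^c_i$ with $i\geq1$ is the sum of $c_1^iD_i$ and of a $K$-linear combination of $D_1,\ldots,D_{i-1}$.
\end{pa}

\begin{lem}\label{continuity}
For every place $v$ and every $r\geq1$ there is a constant $\gamma$ such that $v(D_if)\geq v(f)-\gamma$ for all $f\in K$ and all $i\leq r$.
In particular the $D_i$ extend continuously to $K_v$.
\end{lem}

\begin{proof}
For $b\geq0$, let $R_b\subset K[\eps]/(\eps^{r+1})$ be the subring of the elements $\sum a_i\eps^i$ with $v(a_i)\geq-bi$ for all $i$.
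Such an element is a unit of $R_b$ as soon as $v(a_0)=0$.
Since $\OO_v$ is a localization of a finitely generated $k$-algebra, for $b$ large we have $\tau(\OO_v)\subset R_b$ and $\tau(\pi_v)/\pi_v\in R_b$.
Then $\tau(f)/f$ is a unit of $R_b$ when $f\in\OO_v^\times$ and when $f=\pi_v$, hence for every $f\in K^\times$.
We can take $\gamma=br$.
\end{proof}

\begin{pa}
A \emph{differential polynomial} in $n$ variables, of order at most $r$, is an element $Q$ of the polynomial ring $K[Z_{ij}\mid 0\leq i\leq r,\ 1\leq j\leq n]$.
For $z\in K_v^n$ we denote by $Q[z]$ the result of substituting $D_iz_j$ for $Z_{ij}$.
By Lemma~\ref{continuity}, the set
\[
\Sol_v(Q)=\{z\in K_v^n\mid Q[z]=0\}
\]
is closed in $K_v^n$.
\end{pa}

\begin{pa}\label{pairs}
By a \emph{pair} $(X,D)$ we mean an integral projective $K$-scheme $X$ of dimension $n\geq1$ together with a reduced, possibly empty, divisor $D$, such that one of the following conditions holds:
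\begin{enumerate}
\item $X$ is smooth over $K$ and $D$ has strict normal crossings relative to $K$;
\item $k$ is perfect, $X$ is regular and $D$ has strict normal crossings.
\end{enumerate}
We say that the pair is \emph{of general type} if the line bundle $\omega_{X/K}(D)$ is big.

In both cases the pair spreads out as follows.
There are a dense affine open subset $U$ of $C$, smooth over $k$, and an integral projective $U$-scheme $\cX$ with generic fiber $X$, which is smooth over $k$.
Moreover, Zariski locally on $\cX$ there are \'etale coordinates $y_0,\ldots,y_n$ over $k$ such that the closure $\cD$ of $D$ is defined by the product of some of the $y_j$.
We call $(\cX,\cD)$ a \emph{model} of the pair.

A subset $\Sigma$ of $X(K)$ is \emph{integral} if, for some model, all its points extend to sections of $\cX\setminus\cD\to U$.
This remains true after shrinking $U$.
The usual sets of $S$-integral points of $X\setminus D$ are integral.
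If $D$ is empty, then $X(K)$ itself is integral.
\end{pa}

\begin{pa}
Fix a model and an integer $r\geq1$.
The jet scheme $J_r(\cX/k)$ represents the functor $R\mapsto\cX\big(R[\eps]/(\eps^{r+1})\big)$ on $k$-algebras.
It is the relative spectrum of an $\OO_\cX$-algebra $\cH$, generated by symbols $d_if$ with $1\leq i\leq r$ and $f\in\OO_\cX$.
The relations say that $f\mapsto f+\sum(d_if)\eps^i$ is a homomorphism of $k$-algebras.
We grade $\cH$ by giving $d_if$ weight $i$.
In \'etale coordinates, $\cH$ is the polynomial algebra on the $d_iy_j$.

Let $\cA$ be the algebra obtained by adjoining to $\cH$ the elements $d_if/f$, for the local functions $f$ that are invertible outside $\cD$.
The expression $1+\sum(d_if/f)\eps^i$ is multiplicative in $f$.
Therefore, in coordinates as in~\ref{pairs}, $\cA$ is the polynomial algebra on the elements
\[
\xi_{ij}=\begin{cases}d_iy_j/y_j&\text{if $y_j$ is a factor of the equation of $\cD$,}\\ d_iy_j&\text{otherwise.}\end{cases}
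\]
The part of weight $m$ of $\cA$ is a vector bundle $\cE_{r,m}$, whose sections are the \emph{logarithmic jet differentials}.
We use the same notation for its restriction to $X$.
\end{pa}

\begin{lem}\label{filtration}
Set $\cV=\Omega_{\cX/k}(\log\cD)$.
Then $\cE_{r,m}$ has a filtration by subbundles whose associated graded bundle is
\[
S_{r,m}(\cV)=\bigoplus_{l_1+2l_2+\cdots+rl_r=m}\Sym^{l_1}\cV\otimes\cdots\otimes\Sym^{l_r}\cV.
\]
Moreover, $\det\cV|_X\cong\omega_{X/K}(D)$.
\end{lem}

\begin{proof}
Let $\cI\subset\cA$ be the ideal of the elements of positive weight.
The graded algebra of the $\cI$-adic filtration is $\Sym(\cI/\cI^2)$, and the $\xi_{ij}$ form a local basis of $\cI/\cI^2$.
Modulo $\cI^2$ the map $f\mapsto d_if$ is a $k$-derivation.
It identifies $\cV$ with the part of weight $i$ of $\cI/\cI^2$, since it sends $dy_j/y_j$ or $dy_j$ to $\xi_{ij}$.
Taking parts of weight $m$ proves the first claim.
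The second one holds because $\omega_{\cX/k}$ and $\omega_{\cX/U}$ differ by the pullback of $\omega_{U/k}$.
\end{proof}

\begin{pa}\label{nabla}
Let $x$ be a point of $(X\setminus D)(K)$ and let $c\in K^r$.
Composing the $k$-morphism $x\colon\Spec K\to\cX$ with $\Spec\delta^c$, we obtain a $K$-point $\nabla_cx$ of $J_r(\cX/k)$ lying over $x$.
For every function $f$ regular at $x$ we have
\[
(d_if)(\nabla_cx)=\delta^c_i\big(f(x)\big).
\]
In particular, a section $P$ of $\cE_{r,m}$ over $X$ has a value $P(\nabla_cx)\in K$.
\end{pa}

\section{Existence of jet differentials}\label{s:sections}

In this section we prove the form of the theorem of Demailly \cite{Dem11} and Cadorel \cite{Cad} that we need, Proposition~\ref{existence}.
The idea is that, when $r$ is large, almost all the weights occurring in $S_{r,m}(\cV)$ are close to one and the same power of $\det\cV$.
We start with two lemmas, the first of which is standard.

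\begin{lem}\label{growth}
Let $Y$ be a projective scheme over a field, let $L_1,\ldots,L_s$ be line bundles on $Y$, and let $\cF$ be a coherent sheaf whose support has dimension at most $n$.
For $a\in\Z^s$ set $L^a=\bigotimes L_j^{a_j}$ and $|a|=\max|a_j|$.
Then $h^i(Y,\cF\otimes L^a)=O\big((1+|a|)^n\big)$ for every $i$.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear.
The sheaf $\cF$ has a finite filtration whose quotients are nonzero ideal sheaves on integral closed subschemes.
By induction we can therefore assume that $Y$ is integral of dimension $n$ and that $\cF=\OO_Y$.
Write $L_j=\OO_Y(B-B')$, with $B$ and $B'$ effective Cartier divisors.
Then $L^a(-B')$ injects both into $L^a$ and into $L^a\otimes L_j$.
Each cokernel is the twist by $L^a$ of a fixed sheaf with support of dimension less than $n$.
Hence $h^i(L^a)$ changes by $O\big((1+|a|)^{n-1}\big)$ when one coordinate of $a$ changes by one, and the lemma follows.
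\end{proof}

\begin{pa}\label{weights}
Fix an integer $\rho\geq1$.
Let $\Lambda_{r,m}$ be the set of the families $l=(l_{ij})$ of nonnegative integers, with $1\leq i\leq r$ and $1\leq j\leq\rho$, such that $\sum i\,l_{ij}=m$.
We set
\[
a_j(l)=\sum_{i=1}^rl_{ij}\qquad\text{and}\qquad\nu_r=\frac1{\rho r}\Big(1+\frac12+\cdots+\frac1r\Big).
\]
\end{pa}

\begin{lem}\label{moments}
For every $j$ and every $n\geq1$ we have
\[
\lim_{r\to\infty}\ \lim_{m\to\infty}\ \frac1{\#\Lambda_{r,m}}\sum_{l\in\Lambda_{r,m}}\Big(\frac{a_j(l)}{\nu_rm}-1\Big)^{2n}=0.
\]
\end{lem}

\begin{proof}
Set $M=\rho r$.
Forgetting $l_{11}$ identifies $\Lambda_{r,m}$ with the set of lattice points in the $m$-th dilate of a simplex of dimension $M-1$.
Hence, as $m\to\infty$, the points $(i\,l_{ij}/m)$ become equidistributed in the simplex $\{x_{ij}\geq0,\ \sum x_{ij}=1\}$ for its uniform probability measure.
The inner limit is thus the expectation of $(T/\nu_r-1)^{2n}$, where $T=\sum_ix_{ij}/i$.
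It is enough to show that $\mathbb E(T^s)/\nu_r^s$ tends to $1$ for every fixed $s\geq1$.

A monomial $x^\alpha$ of degree $s$ has expectation $\alpha!/\big(M(M+1)\cdots(M+s-1)\big)$.
Therefore
\[
\mathbb E(T^s)=\frac{s!\,h_s(1,\frac12,\ldots,\frac1r)}{M(M+1)\cdots(M+s-1)},
\]
where $h_s$ is the complete symmetric polynomial of degree $s$.
Write $\sigma_e=\sum_{i\leq r}i^{-e}$.
The numerator is the sum, over the permutations of $s$ letters, of the products $\prod\sigma_e$, where $e$ runs through the lengths of the cycles.
As $r\to\infty$ we have $\sigma_1\to\infty$, while $\sigma_e<2$ for $e\geq2$.
So the numerator is asymptotic to $\sigma_1^s$.
The denominator is asymptotic to $M^s$, and $\nu_r=\sigma_1/M$.
\end{proof}

\begin{prop}\label{existence}
Let $X$ be a normal integral projective scheme of dimension $n\geq1$ over a field.
Let $\cV$ be a vector bundle on $X$ with big determinant, and let $A$ be a line bundle.
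Then there exist $r,m\geq1$ with the following property: if a vector bundle $\cE$ has a filtration by subbundles with associated graded bundle $S_{r,m}(\cV)$, then $H^0(X,\cE\otimes A^{-1})\neq0$.
\end{prop}

\begin{proof}
The proof is divided into three steps.

\smallskip
\emph{Step 1: Reduction to line bundles.}
Let $\rho$ be the rank of $\cV$, and let $Y$ be the closure of a rational section of the bundle of complete flags of $\cV$.
Then $Y$ is integral and projective, $\mu\colon Y\to X$ is birational, and $\mu^*\cV$ has a filtration whose quotients are line bundles $L_1,\ldots,L_\rho$.
Since $X$ is normal, $\mu^*$ induces an isomorphism on the global sections of any vector bundle.

Fix an ample line bundle $H$ on $Y$.
By Kodaira's lemma there is an integer $e\geq1$ such that $G=(L_1\otimes\cdots\otimes L_\rho)^e\otimes H^{-1}$ has a nonzero section.
Given $r$, we only consider those $m$ for which $N=\nu_rm$ is an integer divisible by $e$.
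It is enough to find a nonzero section of
\[
\cF=\mu^*(\cE\otimes A^{-1})\otimes G^{-N/e}.
\]
This bundle has a filtration whose quotients are the line bundles
\[
B_l=H^{N/e}\otimes\mu^*A^{-1}\otimes\bigotimes_{j=1}^\rho L_j^{a_j(l)-N},\qquad l\in\Lambda_{r,m}.
\]
By the long exact sequence of cohomology, $h^0-h^1$ is superadditive in short exact sequences.
Hence
\[
h^0(\cF)\geq\sum_{l\in\Lambda_{r,m}}\big(h^0(B_l)-h^1(B_l)\big).
\]

\smallskip
\emph{Step 2: Estimate of each term.}
We claim that there are positive constants $\gamma_1,\gamma_2,N_0$, independent of $r$, $m$ and $l$, such that for $N\geq N_0$ we have
\begin{equation*}
h^0(B_l)-h^1(B_l)\geq N^n\big(\gamma_1-\gamma_2u(l)^{2n}\big),\qquad u(l)=\max_j\Big|\frac{a_j(l)}N-1\Big|.\tag{$*$}
\end{equation*}
Choose $b\geq1$ such that $H^b\otimes\mu^*A^{-1}$ and all the $H^b\otimes L_j^{\pm1}$ are globally generated, and set $\theta=1/(4eb\rho)$.

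Suppose first that $u(l)\leq\theta$.
Then $B_l$ is the tensor product of a globally generated line bundle with $H^s$, where
\[
s=\frac Ne-b-b\sum_j|a_j(l)-N|\geq\frac{3N}{4e}-b.
\]
Fujita's vanishing theorem \cite{Fuj83}, which holds in every characteristic, gives an $s_0$ such that $H^1(Y,H^s\otimes L)=0$ for all $s\geq s_0$ and all nef line bundles $L$.
So for $N$ large we have $h^1(B_l)=0$ and $h^0(B_l)\geq h^0(H^s)\geq\gamma_1N^n$, with $\gamma_1>0$ depending only on $H$ and $e$.

Suppose now that $u(l)>\theta$.
By Lemma~\ref{growth}, $h^1(B_l)$ is at most a constant times $N^n(1+u(l))^n$.
In this range both $(1+u(l))^n$ and $\gamma_1$ are at most a constant times $u(l)^{2n}$.
This proves $(*)$ for a suitable $\gamma_2$.

\smallskip
\emph{Step 3: Conclusion.}
By Lemma~\ref{moments} we can fix $r$ such that, for all large $m$, the average of $u(l)^{2n}$ over $\Lambda_{r,m}$ is less than $\gamma_1/\gamma_2$.
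Take $m$ large and sufficiently divisible.
Summing $(*)$ over $l$ gives $h^0(\cF)>0$.
\end{proof}

\section{Differential equations for rational points}\label{s:equations}

In this section $(X,D)$ is a pair and $\Sigma$ is an integral subset of $X(K)$.
We first show that a jet differential takes values with bounded poles on $\Sigma$, and that the elements of $K$ of bounded degree satisfy a differential equation.
Together with Proposition~\ref{existence}, these two facts give Theorem~\ref{equation}.

\begin{lem}\label{poles}
Let $P\in H^0(X,\cE_{r,m})$ and $c\in K^r$.
There is an effective divisor $\Delta$ on $C$ such that $P(\nabla_cx)\in H^0\big(C,\OO_C(\Delta)\big)$ for every $x\in\Sigma$.
\end{lem}

\begin{proof}
After shrinking $U$ we can assume that $P$ extends to $\cX$, that $t$ is an \'etale coordinate on $U$, and that the $c_i$ are regular on $U$.
Then the $\delta^c_i$ preserve $\OO(U)$.
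For $x\in\Sigma$ the jet $\nabla_cx$ is therefore an $\OO(U)$-point of $J_r\big((\cX\setminus\cD)/k\big)$, and so $P(\nabla_cx)$ has no pole on $U$.

It remains to bound $P(\nabla_cx)$ at each of the finitely many places $v$ outside $U$.
Let $|\cdot|$ be an absolute value associated with $v$, and embed $X$ in a projective space.
Choose finitely many forms $g_\alpha$ of the same degree $d$ such that the affine open sets $X_\alpha=\{g_\alpha\neq0\}$ cover $X$ and each of them carries coordinates $y_j$ as in~\ref{pairs}.
On $X_\alpha$ the section $P$ is a polynomial in the $\xi_{ij}$ with coefficients in $\OO(X_\alpha)$.

By the Nullstellensatz, a power of each homogeneous coordinate lies in the ideal generated by the $g_\alpha$ on $X$.
Hence there is a constant $\kappa>0$ such that every $x\in X(K)$ satisfies
\[
|g_\alpha(x)|\geq\kappa\max_l|x_l|^d
\]
for some $\alpha$.
A regular function on $X_\alpha$ is the quotient of a form by a power of $g_\alpha$, so it is bounded on the points satisfying this inequality.
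This applies to the $y_j$ and to the coefficients of $P$.
By~\ref{nabla}, the value $\xi_{ij}(\nabla_cx)$ is either $\delta^c_i(y_j(x))$ or $\delta^c_i(y_j(x))/y_j(x)$.
Both are bounded by Lemma~\ref{continuity}, and therefore so is $P(\nabla_cx)$.
\end{proof}

\begin{lem}\label{wronskian}
For every $b\geq0$ there is a nonzero differential polynomial $W$ in one variable such that $W[f]=0$ for all $f\in K$ of degree at most $b$.
Its order and its degree are bounded in terms of $b$ and $[K:k(t)]$.
\end{lem}

\begin{proof}
Set $e=[K:k(t)]$, $r=(b+1)(e+1)-1$ and $\varphi=\sum_{i=0}^rZ_i\eps^i$.
Let $W$ be the determinant, in the basis $1,\eps,\ldots,\eps^r$, of the $r+1$ elements
\[
(t+\eps)^a\varphi^l\bmod\eps^{r+1},\qquad0\leq a\leq b,\quad0\leq l\leq e.
\]
For $\varphi=\eps^{b+1}$ these are monic polynomials in $\eps$ of degrees $0,1,\ldots,r$, so $W\neq0$.

If $f$ has degree at most $b$, the irreducible relation between $t$ and $f$ over $k$ has degree at most $b$ in $t$ and at most $e$ in $f$.
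Applying $\tau$ to this relation shows that the elements $(t+\eps)^a\tau(f)^l$ are linearly dependent.
Hence $W[f]=0$.
\end{proof}

\begin{thm}\label{equation}
Let $(X,D)$ be a pair of general type and let $\Sigma\subset X(K)$ be an integral set.
Let $z=(z_1,\ldots,z_n)$ be a separating transcendence basis of $K(X)$ over $K$.
Then there is a nonzero differential polynomial $Q$ in $n$ variables such that $Q[z(x)]=0$ for every $x\in\Sigma$ at which $z$ is defined.
\end{thm}

\begin{proof}
Choose a line bundle $A$ on $X$ with sections $s_0\neq0$ and $s_1$ such that $z_1=s_1/s_0$.
By Lemma~\ref{filtration} and Proposition~\ref{existence}, there is a nonzero section of $\cE_{r,m}\otimes A^{-1}$ for some $r$ and $m$.
Multiplying it by $s_0$ and by $s_1$, we obtain sections $P_0\neq0$ and $P_1=z_1P_0$ of $\cE_{r,m}$ over $X$.

The functions $t,z_1,\ldots,z_n$ are \'etale coordinates over $k$ at the generic point of $\cX$.
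So $P_0$ is a nonzero polynomial in the $d_it$ and the $d_iz_j$, with coefficients in $K(X)$.
Since $K$ is infinite, we can choose $c\in K^r$ with $c_1\neq0$ such that this polynomial remains nonzero after the substitution $d_it=c_i$.
By~\ref{hasse}, the $\delta^c_i$ are obtained from the $D_i$ by an invertible triangular transformation.
We thus find a nonzero polynomial $R\in K(X)[Z_{ij}\mid i\geq1]$ such that
\[
P_0(\nabla_cx)=R\big(x;D_iz_j(x)\big)
\]
for all the rational points $x$ of a dense open subset $X^\circ$ of $X\setminus D$ on which $z$ is defined.

The norm of $R$ from $K(X)$ to $K(z)$ is a nonzero multiple of $R$.
Clearing its denominators and writing $Z_{0j}$ for $z_j$, we obtain a nonzero differential polynomial $Q_1$.
Shrink $X^\circ$ so that the coefficients of $Q_1/R$ are regular on it.
Then $Q_1[z(x)]=0$ for every $x\in X^\circ(K)$ such that $P_0(\nabla_cx)=0$.

Now let $x\in\Sigma\cap X^\circ(K)$ be such that $P_0(\nabla_cx)\neq0$.
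We have
\[
z_1(x)=P_1(\nabla_cx)/P_0(\nabla_cx).
\]
By Lemma~\ref{poles}, the numerator and the denominator are sections of $\OO_C(\Delta)$ for an effective divisor $\Delta$ independent of $x$.
Hence $z_1(x)$ has degree at most $\deg\Delta$.
Lemma~\ref{wronskian} gives a nonzero differential polynomial $Q_2$, independent of $x$, such that $Q_2[z(x)]=0$.

Finally, $X\setminus X^\circ$ has dimension less than $n$.
So there is a nonzero polynomial $Q_0\in K[Z_{01},\ldots,Z_{0n}]$ that vanishes at $z(x)$ for every $x\notin X^\circ$ at which $z$ is defined.
The product $Q=Q_0Q_1Q_2$ has the required property.
\end{proof}

\section{Closures of rational points}\label{s:closures}

In this section we show that the solutions of a nonzero differential polynomial form a small subset of $K_v^n$, and we deduce our main results.

\begin{prop}\label{interior}
If $Q$ is a nonzero differential polynomial in $n$ variables, then $\Sol_v(Q)$ is nowhere dense in $K_v^n$ for every place $v$.
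\end{prop}

\begin{proof}
Suppose that the closed set $\Sol_v(Q)$ contains a ball, with center $z^0$, and let $r$ bound the order of $Q$.
Set $k_0=\Q$ in characteristic zero.
In characteristic $p$ set $k_0=\F_p[\pi_v^{p^e}]$, where $p^e>r$.
In both cases $k_0$ is an infinite subring of $\OO_v$, and $D_0,\ldots,D_r$ are $k_0$-linear.

Choose $g\in K^\times$ of sufficiently large valuation.
For all $w_{aj}\in k_0$, the point with coordinates
\[
z_j=z_j^0+\sum_{a=0}^rw_{aj}\,g\,t^a
\]
then lies in the ball.
The elements $\tau(g)(t+\eps)^a$ form a basis of $K[\eps]/(\eps^{r+1})$.
Hence the vector $(D_iz_j)$ is obtained from $(w_{aj})$ by an invertible affine transformation over $K_v$.
Composing $Q$ with this transformation gives a nonzero polynomial that vanishes on $k_0^{n(r+1)}$.
This is impossible, because $k_0$ is infinite.
\end{proof}

\begin{pa}
When $k$ is finite, we denote by $q_v$ the cardinality of the residue field at $v$, and we normalize the absolute value by $|\pi_v|=q_v^{-1}$.
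Then $K_v^n$ has Hausdorff dimension $n$.
Analytic isomorphisms are locally bi-Lipschitz, so the Hausdorff dimension $\dim_H$ of a subset of $Y(K_v)$ is well defined for every smooth $K$-variety $Y$.
\end{pa}

\begin{prop}\label{hausdorff}
Assume that $k$ is finite of characteristic $p$, and let $Q$ be a nonzero differential polynomial in $n$ variables of order at most $r$.
Then:
\begin{enumerate}
\item if $p^e>r$, we have $\dim_H\Sol_v(Q)\leq n-p^{-e}$;
\item if $r<p$ and $\deg Q<p$, we have $\dim_H\Sol_v(Q)\leq n-1+r/p$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F$ be the subfield of the $p^e$-th powers in $K_v$.
With the induced absolute value, $F^s$ has Hausdorff dimension $s/p^e$.
It follows that the $F$-points of an affine $F$-variety of dimension $s$ have Hausdorff dimension at most $s/p^e$.
Indeed, we can replace the variety by the Zariski closure of its $F$-points, which is generically smooth.
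We then apply the implicit function theorem on the smooth locus and induction on its complement.

Since $D_1t=1$, the element $t$ is not a $p$-th power in $K_v$.
So $1,t,\ldots,t^{p^e-1}$ is a basis of $K_v$ over $F$.
Writing $z_j=\sum_aw_{aj}t^a$ gives a bi-Lipschitz identification of $K_v^n$ with $F^{np^e}$.
The maps $D_0,\ldots,D_r$ are $F$-linear, and the matrix $(D_it^a)$ has rank $r+1$.
Hence $Q[z]$ is a nonzero polynomial in $w$ with coefficients in $K_v$.
Expanding these coefficients in our basis, we see that $\Sol_v(Q)$ is contained in an algebraic hypersurface of $F^{np^e}$.
This proves (i).

To prove (ii) we take $e=1$ and use induction on $\deg Q$.
If $Q$ is constant it has no solution.
Otherwise, since $\deg Q<p$, some partial derivative $Q'=\partial Q/\partial Z_{sj}$ is nonzero, and by induction we can disregard the solutions of $Q'$.
Let $z$ be a solution of $Q$ with $Q'[z]\neq0$.
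Consider $Q$ as a polynomial map $F^{np}\to F^p$.
Its differential at $z$, restricted to the $j$-th copy of $K_v$, is
\[
u\longmapsto\sum_{i=0}^r\frac{\partial Q}{\partial Z_{ij}}[z]\ \frac{D_1^iu}{i!}.
\]
This is a nonzero linear differential operator of order at most $r$.
Its kernel has dimension at most $r$ over the field of constants $F$ of $D_1$, so its rank is at least $p-r$.
Near $z$, the set $\Sol_v(Q)$ is therefore contained in an $F$-analytic submanifold of dimension $np-p+r$.
\end{proof}

We can now prove the main result of the paper.

\begin{thm}\label{main}
Let $(X,D)$ be a pair of general type and of dimension $n$, and let $\Sigma\subset X(K)$ be an integral set; for instance, $D=\emptyset$ and $\Sigma=X(K)$.
Then:
\begin{enumerate}
\item for every place $v$, the set $\Sigma$ is nowhere dense in $X(K_v)$;
\item if $k$ is finite, there is an $\eta>0$ such that, for every $v$, the closure of $\Sigma$ in $X(K_v)$ has Hausdorff dimension at most $n-\eta$, and hence measure zero;
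\item if $k$ is finite, there are constants $r$ and $\gamma$ such that, for all but finitely many $v$, the image of $\Sigma$ in $\cX(\OO_v/\pi_v^{r+1})$ has at most $\gamma\,q_v^{n(r+1)-1}$ elements.
\end{enumerate}
\end{thm}

\begin{proof}
The extension $K_v/K$ is separable, because $\OO_v$ is excellent.
So $X_{K_v}$ is regular, and its rational points are smooth points.
Cover the smooth locus of $X$ by finitely many open sets $V$, each with an \'etale map $z\colon V\to\mathbb A^n_K$.
The sets $V(K_v)$ form an open cover of $X(K_v)$, and $z\colon V(K_v)\to K_v^n$ is a local analytic isomorphism.
Let $Q$ be the differential polynomial that Theorem~\ref{equation} associates with $z$.
The intersection of the closure of $\Sigma$ with $V(K_v)$ is contained in $z^{-1}\big(\Sol_v(Q)\big)$.
Since $Q$ does not depend on $v$, statements (i) and (ii) follow from Propositions~\ref{interior} and~\ref{hausdorff}(i).

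We now prove (iii).
As $\cX$ is regular, the sections of $\cX\to U$ lie in the smooth locus of this morphism.
Cover that locus by finitely many open sets $\cW$ with \'etale maps $z\colon\cW\to\mathbb A^n_U$, and let $r$ bound the orders of the corresponding polynomials $Q$.
For almost all $v$, the function $t$ is an \'etale coordinate at $v$, and each $Q$ has a nonzero reduction $\overline Q$ modulo $\pi_v$.
For such $v$ the element $D_1\pi_v$ is a unit, so $\tau$ induces an isomorphism
\[
\OO_v/\pi_v^{r+1}\cong(\OO_v/\pi_v)[\eps]/(\eps^{r+1}).
\]
Let $x\in\Sigma$ reduce to a point of $\cW$ at $v$.
Then $z(x)$ is determined modulo $\pi_v^{r+1}$ by the vector $(D_iz_j(x)\bmod\pi_v)$.
This vector is one of the at most $\deg(Q)\,q_v^{n(r+1)-1}$ zeros of $\overline Q$.
We conclude by observing that the fibers of the \'etale map $z$ on $\OO_v/\pi_v^{r+1}$-points have cardinality bounded independently of $v$.
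\end{proof}

\begin{rem}
If $X$ is smooth and geometrically integral, then $\cX(\OO_v/\pi_v^{r+1})$ has $(1+o(1))\,q_v^{n(r+1)}$ elements by the Lang--Weil estimates.
Part (iii) therefore says that the failure of approximation is already visible to a fixed order at almost all places.
\end{rem}

In large characteristic the bound on the Hausdorff dimension can be made almost optimal.

\begin{thm}\label{largep}
Let $X$ be a smooth, projective and geometrically integral variety of general type and of dimension $n\geq1$ over $\Q(t)$, and denote by $X_p$ its reduction modulo a large prime $p$.
There is a constant $\gamma$ with the following property.
For all large $p$, every power $q$ of $p$ and every place $v$ of $K=\F_q(t)$, the closure of $X_p(K)$ in $X_p(K_v)$ has Hausdorff dimension at most $n-1+\gamma/p$.
\end{thm}

\begin{proof}
Cover $X$ by finitely many open sets with \'etale maps $z$ to $\mathbb A^n$.
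For $p$ large their reductions cover $X_p$ and are still \'etale.
By Proposition~\ref{hausdorff}(ii) and the proof of Theorem~\ref{main}, it is enough to show that for each $z$ the polynomial $Q$ of Theorem~\ref{equation} can be chosen with order and degree bounded independently of $q$.

Carry out the proof of that theorem over $\Q(t)$.
It produces $P_0$, $P_1$, $c$, $X^\circ$, $Q_0$ and $Q_1$.
The proof of Lemma~\ref{poles} uses finitely many further identities: those given by the Nullstellensatz, the local expressions of $P_0$ and $P_1$, and the expressions of their coefficients and of the $y_j$ as quotients of forms.
All these data, together with a model of $X$ on which $P_0$ and $P_1$ are regular, are defined over $\Z[t,1/h]$ for some nonzero $h\in\Z[t]$.
For $p$ large we can use their reductions over $\F_q(t)$, and the reductions of $Q_0$ and $Q_1$ are nonzero.

It remains to bound $\deg\Delta$, which controls $Q_2$ by Lemma~\ref{wronskian}.
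The divisor $\Delta$ is supported at infinity and at the zeros of $h$, a set of places of total degree at most $1+\deg h$.
Its multiplicities are bounded in terms of the constant of Lemma~\ref{continuity} and of the pole orders of the finitely many elements of $\Z[t,1/h]$ occurring in our data.
These pole orders are bounded independently of $p$.
Moreover, over $\F_q(t)$ we have $v(D_if)\geq v(f)-i$ at every place.
So $\deg\Delta$ is bounded.
\end{proof}

\begin{ex}
The term $n-1$ cannot be lowered.
If $X$ is a smooth quintic surface in $\PP^3$ containing a line, or the blowup of a rational point on any variety of general type of dimension $n\geq2$, then the closure of the rational points contains a copy of $\PP^{n-1}(K_v)$.
\end{ex}

\section{Weak approximation}\label{s:applications}

In this section we collect some consequences of Theorem~\ref{main}.
All varieties are geometrically integral and of positive dimension.

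\begin{pa}
Let $K$ be a global function field.
A smooth $K$-variety $Y$ has points over almost all the $K_v$, by the Lang--Weil estimates and Hensel's lemma.
It satisfies \emph{weak weak approximation} if, for some finite set of places $S$, the product $\prod_{v\notin S}Y(K_v)$ is nonempty and $Y(K)$ is dense in it.
\end{pa}

\begin{cor}
Let $Y$ be a smooth variety over a global function field $K$.
Assume that $Y$ admits a dominant and separable rational map to a smooth projective variety of general type $X$.
Then $Y(K)$ is nowhere dense in $Y(K_v)$ for every $v$.
In particular, $Y$ does not satisfy weak weak approximation.
\end{cor}

\begin{proof}
The map is defined and smooth on a dense open subset $Y^\circ$ of $Y$.
The set $Y^\circ(K_v)$ is open and dense in $Y(K_v)$, and $Y^\circ(K_v)\to X(K_v)$ is continuous and open.
So the inverse image of the closure of $X(K)$ is nowhere dense, by Theorem~\ref{main}(i).
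\end{proof}

\begin{cor}
Let $X$ be a smooth projective variety of general type over a global function field $K$.
\begin{enumerate}
\item If the cokernel of $\Br K\to\Br X$ is finite and the Brauer--Manin set $X(\mathbb A_K)^{\Br}$ is nonempty, then $X(K)$ is not dense in $X(\mathbb A_K)^{\Br}$.
\item If $X$ is a complete intersection of dimension at least three in a projective space and $X(\mathbb A_K)\neq\emptyset$, then $X$ violates weak approximation, although $X(\mathbb A_K)^{\Br}=X(\mathbb A_K)$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i) the Brauer--Manin set is open in $X(\mathbb A_K)$.
Its projection to $X(K_v)$ is then open and nonempty, so it is not contained in the closure of $X(K)$.
In (ii) the map $\Br K\to\Br X$ is an isomorphism by \cite[Appendix A]{PV04}, and we can apply (i).
\end{proof}

\begin{ex}
Let $q$ be prime to $6$.
The sextic threefold in $\PP^4$ defined over $\F_q(t)$ by
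\[
x_0^6-x_1^6+x_2^6-x_3^6+t\,x_4^6=0
\]
is smooth, simply connected and of general type.
It has infinitely many rational points and no nonconstant Brauer class.
At every place, almost all of its local points cannot be approximated by rational points.
\end{ex}

\begin{cor}
Let $g\geq24$, and let $M$ be the moduli scheme of smooth curves of genus $g$ without nontrivial automorphisms.
Let $K$ be a global function field whose characteristic is sufficiently large in terms of $g$.
Then, for every $v$, the closure of $M(K)$ has measure zero in $M(K_v)$.
In other words, almost no curve of genus $g$ over $K_v$ is a limit of curves defined over $K$.
\end{cor}

\begin{proof}
By \cite{HM82,EH87}, $M_\Q$ is birational to a smooth projective variety $X$ such that a multiple of its canonical divisor is the sum of an ample and an effective divisor.
These properties persist modulo all large primes.
We apply Theorem~\ref{main}(ii) to $X_K$.
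This suffices, because the complement of a common dense open subset of $M_K$ and $X_K$ has measure zero in $M(K_v)$.
\end{proof}

Since the field of constants in Theorem~\ref{main}(i) is arbitrary, we can also treat function fields of higher dimension.

\begin{cor}
Let $B$ be a smooth variety over a perfect field $k_0$, set $K=k_0(B)$, and let $v$ be the valuation associated with a prime divisor of $B$.
If $X$ is a smooth projective $K$-variety of general type, then $X(K)$ is nowhere dense in $X(K_v)$.
\end{cor}

\begin{proof}
At a general point of the divisor, choose \'etale coordinates $t,u_1,\ldots,u_s$ on $B$ such that the divisor is defined by $t=0$.
Set $k=k_0(u_1,\ldots,u_s)$.
Then $K$ is a finite separable extension of $k(t)$, and $v$ is trivial on $k$.
So Theorem~\ref{main}(i) applies.
\end{proof}

\begin{rem}
Our method needs a derivation of $K$, and it says nothing about number fields.
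It also does not prove the geometric Bombieri--Lang conjecture in characteristic zero.
That would require, for varieties that are not isotrivial, an equation of order zero in Theorem~\ref{equation}.
In positive characteristic Shioda's surfaces show that equations of positive order cannot be avoided.
It would be interesting to know whether the constant $\eta$ of Theorem~\ref{main}(ii) can be bounded below in terms of $n$ and $p$ alone.
\end{rem}

\end{document}
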